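\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ag}{\mathcal A_g}
\newcommand{\Hg}{\mathcal H_g}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CG}{\mathcal G}
\newcommand{\CL}{\mathcal L}
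\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\bM}{\mathbf M}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sU}{\mathsf U}
\newcommand{\pr}{\mathsf p}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\ep}{\varepsilon}

\title{Unlikely intersections in the hyperelliptic locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Pink's conjecture for the hyperelliptic locus in $\mathcal A_g$, $g\geq9$, and for all its Hodge generic subvarieties, with respect to a large class of special subvarieties of PEL type. The class consists of those which keep three independent Rosati-skew endomorphisms after any factor of dimension at most two is removed. The main step is a height bound, polynomial in the degree, on a base of arbitrary dimension. It follows from relations among local monodromy operators and a form of Runge's method on level covers. As an application, we bound the ranks of Zariski-general quadratic twists of all constant elliptic curves at once.
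\end{abstract}

\maketitle

\section{Introduction}

Let $\Hg\subset\Ag$ be the locus of Jacobians of smooth hyperelliptic curves of genus $g$. It has dimension $2g-1$ and is Hodge generic, that is, it lies in no proper special subvariety \cite{acampo}. Pink's conjecture \cite[Conjecture~1.3]{pink} predicts that its points on special subvarieties of codimension at least $2g$ are not Zariski dense. We prove this for a large class of special subvarieties of PEL type, allowing the endomorphism rings to vary without bound.

For a complex abelian variety $A$ with Rosati involution $\dagger$, put
\[
r(A):=\dim_\Q\{f\in\End^0(A):f^\dagger=-f\}.
\]
This number depends only on the isogeny class of $A$. Let $\Sigma$ be the set of $J\in\Hg(\CC)$ such that $r(B)\geq3$ for every abelian subvariety $B\subset J$ of codimension at most $2$. For $g\geq9$, every point of $\Sigma$ lies on a special subvariety of codimension at least $2g$; see Section~\ref{sec:counting}.

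\begin{theorem}\label{thm:main}
Let $g\geq9$. Then $\Sigma$ is contained in a finite union of proper special subvarieties of $\Ag$.

In particular, if $V\subset\Hg$ is an irreducible Hodge generic subvariety of any dimension, such as $\Hg$ itself, then $\Sigma\cap V$ is not Zariski dense in $V$.
\end{theorem}

Earlier results of this kind concern curves. Andr\'e \cite[Chapter~X]{andre} bounded the heights of fibres with exceptional endomorphisms in a one-parameter family with a multiplicative degeneration. Daw and Orr \cite{daworr} and Urbanik \cite{urbanik} obtained finiteness theorems for degenerating curves by constructing relations at finite places. The boundary hypothesis was recently removed for curves in $\mathcal A_2$ by OpenAI \cite{oaiqm,oaisq} and for curves in $Y(1)^3$ by Papas \cite{papasY3}.

In higher dimension one knows the Andr\'e--Oort conjecture \cite{tsimerman}, the Andr\'e--Pink--Zannier conjecture \cite{ry}, the geometric part of the Zilber--Pink conjecture \cite{dawren,bku}, and results for subvarieties not defined over $\Qb$ \cite{adef}. These do not control isolated non-CM points in varying isogeny classes on a subvariety defined over $\Qb$. To our knowledge, no instance of Theorem~\ref{thm:main} involving such points was known for $V=\Hg$.

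Theorem~\ref{thm:main} is not the whole of Pink's conjecture for $\Hg$. It says nothing about Jacobians with $r\leq2$, such as those with real multiplication only. Our proof that the relations below are non-trivial needs three skew endomorphisms.

\subsection{Outline of the construction}
If a hyperelliptic curve has large height, then at many places some of its branch points form a tight cluster. Rotating the cluster defines a local monodromy operator $\rho$ on the $\ell$-torsion of the Jacobian. We show that $\rho$ is in special position with respect to the endomorphisms. The corresponding point of the level-$\ell$ cover can therefore approach only a small proportion of the boundary, and Runge's method applies.

The use of one relation at many places follows the method of Bombieri \cite{bombieri} and Andr\'e \cite{andre}. Runge's method was applied to level covers by Bilu and Parent \cite{biluparent} and by Le Fourn \cite{lefourn}. Here $\ell$ is an auxiliary prime which grows with the degree of the point.

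\subsubsection{Even clusters}
In this case $\rho$ is a transvection. At places of odd residue characteristic, the cyclotomic character forces $\tr((\rho-1)f)=0$ for every endomorphism $f$.

\subsubsection{Odd clusters}
In this case $\rho$ is an involution. It comes from an automorphism of a degenerate fibre that has the same reduction as our Jacobian. The comparison of endomorphisms on a common reduction appears in \cite{andremots}. Commutation with Frobenius was used in \cite{papascm} to obtain a relation independent of the place; see also \cite{dop}.

We take three further devices from \cite{oaiqm,oaisq}: pairing a point with a Frobenius conjugate, adjoining the ratio of the two local parameters as a coordinate, and descending through subvarieties of controlled degree and height.

\subsection{Height bounds and applications}
Let $\CM$ be the moduli space of $2g+2$ distinct ordered points on $\mathbb P^1$. The map $\CM\to\Hg$, $s\mapsto J_s$, is finite and surjective, and we also write $\Sigma$ for the preimage of $\Sigma$ in $\CM$. For $s\in\CM(\Qb)$, let $h(s)$ be the maximum of $2$ and the absolute logarithmic heights of the cross-ratios of $s$.

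\begin{theorem}\label{thm:height}
Let $g\geq9$, and let $V\subset\CM$ be an irreducible subvariety of positive dimension, defined over $\Qb$, with Hodge generic image. There are a proper closed subset $Z\subset V$ and a constant $c$ such that
\[
h(s)\leq c\,[\Q(s):\Q]^c\qquad\text{for all }s\in\Sigma\cap(V\setminus Z)(\Qb).
\]
\end{theorem}

Theorem~\ref{thm:main} follows from this by the strategy of Pila and Zannier \cite{pz}. We record two consequences.

\begin{cor}\label{cor:applications}
Let $g\geq9$. There is a dense Zariski open set of squarefree polynomials $f\in\CC[t]$ of degree $2g+2$ with the following properties.
\begin{enumerate}
\item If the Jacobian of $y^2=f(t)$ is simple, then its endomorphism algebra is a totally real field, a CM field of degree at most $4$, or a totally indefinite quaternion algebra over $\Q$ or a real quadratic field.
\item For every elliptic curve $E/\CC$, the quadratic twist of $E$ by $f$ has rank at most $6$ over $\CC(t)$. If $E$ has no CM, the rank is at most $4$.
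\end{enumerate}
\end{cor}

\subsection{Notation}
Throughout, $g\geq9$, $n=2g+2$ and $\Qb\subset\CC$. We write $\Lambda=H_1(J_s,\Z)$. The adjoint for the symplectic form $\langle\ ,\ \rangle$ is denoted by $\dagger$. An operator is \emph{symmetric} if $f^\dagger=f$ and \emph{skew} if $f^\dagger=-f$.

An \emph{embedding} is an embedding $\iota$ of a sufficiently large Galois number field $K$ into $\Qb_p$, for some $p\leq\infty$. It has weight $1/[K:\Q]$, and $\int$ denotes the weighted sum over embeddings. When $K$ is enlarged, a set of embeddings is replaced by the set of all their extensions.

The endomorphisms of $J_s$ are defined over an extension of $\Q(s)$ of bounded degree \cite{silverberg}, and the Faltings height of $J_s$ is $O(h(s))$ \cite{faltings}. By the endomorphism estimates \cite{mw,gr}, $\End^0(J_s)$ is therefore spanned by endomorphisms $f$ with
\begin{equation}\label{eq:mw}
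\tr(ff^\dagger)\ll\bigl([\Q(s):\Q]\,h(s)\bigr)^{O(1)}.
\end{equation}

\section{Monodromy of hyperelliptic families}

\subsection{Global monodromy}
For an irreducible $W\subset\CM_\CC$, let $\bM_W$ be the connected algebraic monodromy group of $\Lambda$ on the smooth locus $W^\sm$. It is a semisimple $\Q$-group, normalized by the generic Mumford--Tate group \cite{andremt}. The smallest weakly special subvariety $\langle W\rangle\subset\Ag$ containing the image of $W$ is uniformized by an orbit of $\bM_W(\R)^+$ \cite{moonen}. Put $\operatorname{def}(W)=\dim\langle W\rangle-\dim W$.

\begin{lemma}\label{lem:satake}
Suppose that a weakly special subvariety of $\Ag$, attached to a connected semisimple $\Q$-group $\bM$, has codimension at most $2g-1$. Then there is an orthogonal decomposition $\Lambda_\Q=\sA\oplus\sB$ with $\dim\sA\leq4$ such that $\bM=\bM'\times\Sp(\sB)$, where $\bM'\subset\Sp(\sA)$.
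\end{lemma}

\begin{proof}
We use Satake's classification \cite{satake}. The non-compact simple factors $\bM_i$ of $\bM_\R$ are supported on mutually orthogonal symplectic subspaces $\Lambda_i$, of dimensions $2g_i$ say. The symmetric space of $\bM_i$ has dimension at most $g_i^2/4$, unless $\bM_i=\Sp(\Lambda_i)$.

Let $g_1$ be the largest $g_i$. If $g_1\leq2$, the subvariety has dimension at most $3g/2$. If $3\leq g_1\leq g-3$, it has codimension at least $g_1(g-g_1)\geq3g-9$. If $g_1\geq g-2$ and $\bM_1\neq\Sp(\Lambda_1)$, it has dimension at most $g^2/4+3$. Since $g\geq9$, the codimension is at least $2g$ in all three cases.

Hence $g_1\geq g-2$ and $\bM_1=\Sp(\Lambda_1)$. The other simple factors commute with $\bM_1$, so they act trivially on $\Lambda_1$. Thus $\bM_1$ is the only factor of its dimension, and it is defined over $\Q$.
\end{proof}

\begin{prop}\label{prop:Z}
Let $V$ be as in Theorem~\ref{thm:height}. There is a proper closed subset $Z\subset V$, the preimage of a finite union of special subvarieties, which contains every irreducible $W\subset V$ with $\dim W>0$ and $\operatorname{def}(W)<\operatorname{def}(V)$.

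If $\dim W>0$ and $W\not\subset Z$, then $\bM_W$ is as in Lemma~\ref{lem:satake}, and $\sA\oplus\sB$ is a decomposition of variations of Hodge structure on $W^\sm$.
\end{prop}

\begin{proof}
A subvariety of $V$ is weakly optimal if every strictly larger one has strictly larger defect. By \cite[Proposition~6.3]{dawren} and \cite{mpt}, there are finitely many special subvarieties, each with a splitting of its adjoint Shimura datum, such that $\langle W'\rangle$ is a fibre of one of these splittings whenever $W'$ is weakly optimal.

A subvariety $W$ as in the first assertion lies in a weakly optimal $W'$ with $\operatorname{def}(W')<\operatorname{def}(V)$. As $\langle V\rangle=\Ag$, the fibre $\langle W'\rangle$ is neither a point nor $\Ag$. The adjoint group of $\Ag$ is simple, so the corresponding special subvariety is proper. This defines $Z$.

If $\dim W>0$ and $W\not\subset Z$, then $\langle W\rangle$ has codimension less than $\dim V$, and Lemma~\ref{lem:satake} applies. The full monodromy group and the Mumford--Tate group normalize $\bM_W$, so they preserve $\sA$ and $\sB$.
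\end{proof}

We write $\pr$ for the projector onto $\sB$ along $\sA$.

\subsection{Clusters}\label{sec:clusters}
Choose an ordering of the marked points and an integer $2\leq k\leq n-2$. We obtain coordinates $(x,u,w)$ on $\CM$, and a family of curves over it, by writing
\begin{equation}\label{eq:family}
y^2=\prod_{i\leq k}(z-xu_i)\prod_{j>k}(1-w_jz),\qquad u_1=w_n=0,\quad u_2=w_{n-1}=1.
\end{equation}
Let $\|\cdot\|$ be the maximum norm. At a complex point with $|x|\,\|u\|\,\|w\|<1$, a circle separates the first $k$ branch points from the others. Let $\rho\in\Sp(\Lambda)$ be the monodromy obtained by turning $x$ once around $0$. It lifts the Dehn twist about this circle.

The local system $\Lambda/2\Lambda$ is constant. Its elements are the even subsets of $\{1,\dots,n\}$ modulo complementation. There are two cases.
\begin{itemize}
\item If $k$ is even, $\rho$ is the square of the transvection in a class $\delta$. Modulo $2$, this class is $\{1,\dots,k\}$.
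\item If $k$ is odd, $\rho=1-2e$, where $e$ is the symmetric projector onto the homology of the inner part of the curve. Modulo $2$, the lattices $e\Lambda$ and $(1-e)\Lambda$ consist of the even subsets of $\{1,\dots,k\}$ and of $\{k+1,\dots,n\}$.
\end{itemize}

\begin{lemma}\label{lem:nondeg}
Consider a holomorphic map from a punctured disc to $\CM$ along which $x\to0$ and $u,w$ are bounded. Let $\Lambda_\Q=\sA\oplus\sB$ be an orthogonal decomposition of variations over it, with $\dim\sA\leq4$. Suppose that no element of $\Lambda\cap\sA$ reduces to a subset containing exactly one of $1$ and $n$.

If $k$ is even, then $\pr\delta\neq0$. If $k$ is odd, then $\pr e\pr$ is not a scalar on $\sB$.
\end{lemma}

\begin{proof}
The hypothesis shows that $\delta\notin\sA$ for even $k$. For odd $k$, it shows that neither $e\Lambda$ nor $(1-e)\Lambda$ lies in $\sA$.

Suppose that $\ep=\pr e\pr$ is scalar on $\sB$. The operator $\ep-\ep^2=\pr e(1-\pr)e\pr$ has rank at most $4$, so the scalar is $0$ or $1$. Replacing $e$ by $1-e$ if necessary, we may assume that $\pr e\pr=0$.

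Put $x=t^2$. For fixed $(u,w)$, the period map extends to a $t$-disc whose radius is bounded below, and $\rho$ fixes its value at $t=0$. There $e$ is an orthogonal projector for the Hodge metric. The Schwarz lemma gives $\|e\|=O(1)$ and $\|e-e^*\|=O(|x|^{1/2})$ at the points of our punctured disc, where $*$ is the Hodge adjoint. Therefore
\[
\|e\pr\|^2=\|\pr(e^*-e)e\pr\|=O(|x|^{1/2}).
\]
By the Schwarz lemma on the punctured disc, the norm of a non-zero flat operator is bounded below along a ray by a negative power of $|\log|x||$. Hence $e\pr=0$. Taking adjoints gives $e\Lambda\subset\sA$, a contradiction.
\end{proof}

\subsection{Clusters at finite places}
Let $\ell$ be an odd prime. Put $r_\infty=1/2$, put $r_p=(p\ell^{4g^2})^{-4\ell}$ for $p\mid2\ell$, and put $r_p=1$ otherwise.

Let $s\in\CM(\Qb_p)$ satisfy $\|u\|=\|w\|=1$. Fix $u,w$ and let $x$ vary. The torsion points of the Jacobian of \eqref{eq:family} are Puiseux series in $x$. Those of order $\ell$ are series in $x^{1/2\ell}$, by the description of $\rho$.

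\begin{lemma}\label{lem:converge}
The points of order $\ell$ define analytic sections over $0<|x|<r_p$. If $p\nmid2\ell$, so do all points of $\ell$-power order.
\end{lemma}

\begin{proof}
After extracting $x^{1/2\ell}$, the cover of bases of the $\ell$-torsion extends to an unramified cover of the open unit disc. By Dwork and Robba \cite[Theorem~3.1]{dworkrobba}, an algebraic cover of degree $d$ which is unramified over that disc splits over the disc of radius $(pd)^{-2}$. This settles the case $p\mid2\ell$.

Let $p\nmid2\ell$ and put $x=t^2$. Let $O$ be a sufficiently large complete discrete valuation ring containing the coordinates of $s$, with residue field $\overline\F_p$ and uniformizer $\varpi$. The conic $zz'=t^2$ over $O[[t]]$ is a model of the $z$-line. The branch points are the sections $1/z'=u_i$ and $1/z=w_j$, which are constant and avoid the node. Separate them by the blow-ups used for these constant configurations over $O$.

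We obtain a semistable curve of genus zero with disjoint smooth sections. Its nodes have thickness $t^2$ or an element of $O$. Enlarge $O$ so that all constants which occur are squares. Since $p$ is odd, the normalization of this curve in \eqref{eq:family} is semistable. Its $\operatorname{Pic}^0$ is a semiabelian scheme $\CG$ over $O[[t]]$, abelian outside $\varpi t=0$.

Inertia along each of the two divisors acts unipotently on the Tate module, and hence tamely. By Abhyankar's lemma \cite[XIII, \S5]{sga1}, the $\ell^j$-torsion splits after adjoining $\ell^j$-th roots of $\varpi$ and $t$. The resulting sections converge for $0<|t|<1$.
\end{proof}

Suppose now that $|x(s)|<r_p$. Evaluation at $s$ carries the action of the roots of unity on Puiseux series to an action on $J_s[\ell]$. This action does not depend on the choice of roots of $x(s)$. Its image is a cyclic group, which we call the \emph{local monodromy at $s$}. We again denote a generator by $\rho$. If $p\nmid2\ell$, then $\rho$ is defined on $T_\ell J_s$. The construction commutes with $\Gal(\Qb_p/\Q_p)$.

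\begin{lemma}\label{lem:reduction}
Let $p$ be odd, and let $s,s'\in\CM(\Qb_p)$ satisfy $\|u\|=\|w\|=1$ and $|x|<1$. Let $\ell$ range over the primes not dividing $2p$.
\begin{enumerate}
\item If $k$ is even, then $\tr((\rho-1)f)=0$ on $T_\ell J_s$ for every $f\in\End(J_s)$.
\item Let $k$ be odd, and let $\CG_0$ be the semiabelian reduction of $A=J_s\times J_{s'}$. The ring $\CR$ of operators on $T_\ell A$ generated by $\End(A)$ and the two local monodromies $\rho,\rho'$ restricts isomorphically to a subring of $\End(\CG_0)$. This subring, its involution $\dagger$ and the trace on $T_\ell A$ are independent of $\ell$. The trace takes integer values, and $\tr(ff^\dagger)>0$ for $f\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\tau$ be a Galois element fixing $s$ and $f$, with cyclotomic character $\chi(\tau)\neq1$. Then $\tau(\rho-1)\tau^{-1}=\chi(\tau)(\rho-1)$. Thus the trace equals $\chi(\tau)$ times itself.

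(2) Take $\CG$ as in the preceding proof. Since $k$ is odd, its restriction to $t=0$ has abelian generic fibre. The substitution $t\mapsto-t$ induces an automorphism of this abelian variety, which acts as $\rho$. The automorphism extends over $O$, and so acts on the closed fibre of $\CG$. That fibre is also the reduction of $J_s$. Its Tate module lifts to a constant subsheaf of $T_\ell\CG$, so $\rho$ acts on it through the same automorphism for every $\ell$. The same holds for $\rho'$.

We now use the structure of the Tate module under semistable reduction \cite[IX]{sga7}. The ring $\CR$ commutes with an open subgroup of the Galois group. A Frobenius element splits the weight filtration, and the logarithm of inertia identifies $V_\ell A/V_\ell\CG_0$ with the rational Tate module of the torus $T\subset\CG_0$. Hence $V_\ell A\simeq V_\ell\CG_0\oplus V_\ell T$ as $\CR$-modules.

It follows that restriction to $\CG_0$ is injective. The trace is the trace on $\CG_0/T$ plus twice the trace on the cocharacters of $T$. Finally, $\dagger$ induces the Rosati involution on $\CG_0/T$ and the adjoint for the monodromy pairing on $T$. Both are positive.
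\end{proof}

\section{Runge's method on level covers}

\subsection{Small objects}
We will prove Theorem~\ref{thm:height} by contradiction, so we work with sequences and suppress the index. Fix a sequence of real numbers $h\to\infty$. Statements are meant for all large indices, and we pass to subsequences freely.

A real quantity is \emph{small} if it is at most $h^{o(1)}$. A polynomial over $\Qb$ in a fixed number of variables is small if its degree and the absolute logarithmic height of its coefficients are small. A subvariety of a fixed quasi-projective variety is small if the degree and height of its closure are small. Nothing is required of fields of definition.

In fixed dimension, elimination theory and the arithmetic B\'ezout theorem give polynomial bounds for degrees and heights \cite{bgs,kps}. So smallness is preserved by products, intersections, irreducible components, singular loci and images under small rational maps. Small varieties are cut out by small polynomials. The bounds are uniform, so they apply to a small number of objects at once.

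Given a sequence of points $P$, choose a subsequence and a small irreducible variety $W\ni P$ with $\dim W$ minimal. We call $W$ the \emph{hull} of $P$. Every small variety through $P$ contains $W$. In particular, $P$ is a smooth point of $W$.

Put $X=\CM\times\CM$, with the same $k$ in both factors. We embed $X$ in an affine space $\A^N$ by the coordinates
\[
(x,U),\qquad U=(x'/x,u,w,u',w'),
\]
and set $\|U\|=\max(1,|U_1|,|U_2|,\dots)$. Hulls in $X$ are taken to be closed in $\A^N$, and $W^\sm$ denotes the smooth locus of $W\cap X$. The \emph{tube} is the subset $|x|\,\|U\|^3<1$ of $X(\CC)$. A \emph{boundary arc} of $W$ is a holomorphic map from a punctured disc to $W^\sm$, with image in the tube, along which $x\to0$ and $U$ is bounded.

Let $Y\to X$ be the finite \'etale cover which parametrizes bases of $J_s[\ell]$ and $J_{s'}[\ell]$.

\begin{definition}
Consider a point of $Y$ above the tube, or a $p$-adic point of $Y$ with $\|U\|=1$ and $|x|<r_p$. Its \emph{label} is the pair of local monodromy groups, written in the given bases as subgroups of $\GL_{2g}(\F_\ell)$.
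\end{definition}

\subsection{Monodromy of small subvarieties}
Let $W$ be the hull of $P\in X(\Qb)$. Let $\Gamma$ be the monodromy group of $W^\sm$ at $P$, acting on the homology $\Lambda\oplus\Lambda'$ of the two Jacobians. Write $\Gamma_\ell$ for its reduction modulo $\ell$.

\begin{lemma}\label{lem:generators}
In suitable symplectic bases, $\Gamma$ is generated by matrices of small height. The operators $\rho$ along boundary arcs, transported to $P$ inside $W^\sm$, are $\Gamma$-conjugate to a small number of matrices of small height.
\end{lemma}

\begin{proof}
Cover $X(\CC)$ by finitely many simply connected open semialgebraic sets, and trivialize the homology on each. The transition matrices, and the matrices of $\rho$ on the tube, form a fixed finite set.

By the Milnor--Thom bound, these open sets cut $W^\sm$ into a small number of connected pieces. Choose a spanning tree of the incidence graph of the pieces. Transport along the tree is a product of a small number of the fixed matrices. The group $\Gamma$ is generated by the loops which follow the tree, cross one overlap and return along the tree. Both assertions follow.
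\end{proof}

\begin{lemma}\label{lem:density}
Let $d_0$ be fixed and let $Q$ be small. The following holds for all primes $\ell\leq h$, with a small number of exceptions.

Let $S\subset\GL_{4g}$ be a smooth group scheme over $\Z_\ell$ with connected fibres, whose generic fibre lies in the Zariski closure of $\Gamma$. Suppose that a polynomial of degree at most $d_0$ over $\overline\F_\ell$ vanishes on more than $|\Gamma_\ell|/Q$ elements of $\Gamma_\ell$. Then it vanishes on $\gamma S(\overline\F_\ell)$ for some $\gamma\in\Gamma_\ell$.
\end{lemma}

\begin{proof}
Put $d=d_0\lceil16g^2Q\log h+1\rceil$. Consider the matrix of values on $\Gamma$ of the monomials of degree at most $d$. Its rank is attained on words in the generators whose length is at most the number of monomials. Hence it has a non-zero minor of maximal size and small height. We exclude the primes dividing this minor.

For the remaining $\ell$, the polynomials of degree at most $d$ vanishing on $\Gamma_\ell$ are spanned by reductions of integer polynomials vanishing on $\Gamma$. Since $S$ is smooth, they vanish on $S(\overline\F_\ell)$.

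Let $f$ be the given polynomial. A greedy choice covers $\Gamma_\ell$ by at most $Q\log|\Gamma_\ell|+1$ left translates of the zero set of $f$. So a product $\prod_if(\gamma_i\,\cdot)$ of degree at most $d$ vanishes on $\Gamma_\ell$, and thus on $S(\overline\F_\ell)$. By irreducibility, one factor vanishes there.
\end{proof}

\subsection{The Runge inequality}
For a point $P\in X(\Qb)$ and a set $\CS$ of embeddings, we call $\int_\CS\log|x(P)|^{-1}$ the \emph{mass} of $\CS$.

\begin{prop}\label{prop:runge}
Let $P\in X(\Qb)$ have affine height $h(P)=O(h)$ and hull $W$. Let $\eta>0$, with $1/\eta$ small. There is a small $Q$ with the following property.

Let $\ell$ be a small odd prime and $\CL$ a set of labels. Let $\tilde P\in Y$ lie above $P$, and let $\tilde W$ be the component through $\tilde P$ of the preimage of $W$. Suppose that, above each point of each boundary arc, the proportion of points of $\tilde W$ with label in $\CL$ is at most $1/Q$. Let $\CS$ be the set of embeddings at which $\|U(P)\|=1$, $|x(P)|<r_p$, and the label of $\tilde P$ lies in $\CL$. Then $\CS$ has mass at most $\eta h$.
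\end{prop}

\begin{proof}
If $x$ is constant on $W$, then $x(P)$ has small height and there is nothing to prove. So assume that $x$ is non-constant, and put $d=\dim W$. Below, $C_\iota\geq1$ denotes varying constants for which $\int\log C_\iota$ is small.

\smallskip\noindent\emph{Step 1: sheets.}
Choose small linear forms $\xi=(\xi_1,\dots,\xi_{d-1})$ in $U$ such that $(x,\xi)\colon W\to\A^d$ is dominant and every component of $W\cap\{x=0\}$ dominates $\A^{d-1}$. There is a non-zero polynomial $\Pi(x,\xi)$ of small degree such that, over $\Pi\neq0$, the variety $W$ is finite \'etale and contained in $X$. We may also assume that the functions $\Pi U_i$ are integral over $\CC[x,\xi]$, with polynomial growth of small degree.

Write $\Pi=x^j(\Delta_0(\xi)+O(x))$. On a region
\[
0<|x|\leq c_0|\Delta_0(\xi)|(1+\|\xi\|)^{-\deg\Pi}
\]
we have $|\Pi|\geq|x^j\Delta_0|/2$, so $W$ is an unramified cover of this region. Call a connected component of the cover a \emph{finite sheet} if $U$ has no pole on it along $x=0$.

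On a finite sheet, we bound $U$ by the maximum principle in a root of $x$. Shrinking the region, we obtain a power $\Delta$ of $\Delta_0$ and a small integer $a\geq\deg\Delta$ with the following property. Put $\Theta=C(1+\|\xi\|)^a/|\Delta(\xi)|$, for a suitable constant $C$. Then the finite sheets are defined over $0<|x|\leq1/\Theta$, and satisfy $2\|U\|^3\leq\Theta$ there. In particular, they lie in the tube, and labels are locally constant above them.

These choices do not involve $\ell$. We put
\[
c=\lceil(2h(P)/h+1)/\eta\rceil,\qquad Q=2\,d!\,c\,(2+a+ac)^{d-1}.
\]

\smallskip\noindent\emph{Step 2: functions on the cover.}
Fix a projective embedding of the relative Jacobian. The graph of $[\ell]$ is obtained from the diagonal by $O(\log\ell)$ applications of the maps $(v,v')\mapsto(v,2v')$ and $(v,v')\mapsto(v,2v'+v)$. Each multiplies the sum of degree and height by a bounded factor. Thus $Y$ is a small subvariety of a fixed space.

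Choose a quotient of small linear forms which is regular and injective on the fibre above $P$. Multiply it by the least common denominator of the coefficients of its characteristic polynomial over $\Qb(x,U)$. This denominator does not vanish at $P$. We obtain a function $\theta$ on $Y$ which separates the fibre and satisfies a small monic equation over $\Qb[x,U]$.

There is then a small polynomial $\Xi(x,U,\theta)$ which is non-zero on $\tilde W$ and vanishes on all other components above $W$. Choose a basis $\omega_1,\dots,\omega_D$ of $\Qb(\tilde W)$ over $\Qb(x,\xi)$, consisting of products of $\Xi$ with monomials in $U,\theta$ of small degree. For some small integer $L\geq1$, we have
\begin{equation}\label{eq:omega}
|\omega_i|\leq C_\iota\max(|x|,\|U\|)^L
\end{equation}
on $Y$, at every embedding. Put $M=cL$.

\smallskip\noindent\emph{Step 3: the auxiliary function.}
We claim that there are small polynomials $F_i(x,\xi)$ of degree at most $L$, not all zero, such that $F=\sum F_i\omega_i$ is $O(|x|^M)$ on every lift of a finite sheet with label in $\CL$. Since $F$ vanishes on the other components, only the lifts to $\tilde W$ matter.

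Expand $F$ on these lifts as a Puiseux series in $x$. Each coefficient is a holomorphic function on a finite unramified cover of $\{\Delta\neq0\}$. By \eqref{eq:omega} and Cauchy's inequality, a coefficient of order less than $M$ becomes $O((1+\|\xi\|)^H)$ after multiplication by $\Delta^{L+M}$, where $H=L+a(L+M)$. So the $i$-th elementary symmetric function of its values is a polynomial of degree at most $iH$.

Take an integer grid of side $H+1$ in $\{\Delta\neq0\}$. If the coefficient vanishes everywhere above the grid, then this polynomial vanishes to order $i$ at each grid point, and is therefore zero. It thus suffices to impose the vanishing above the grid.

A branch of ramification index $e_0$ imposes $e_0M$ linear conditions. By hypothesis, the sum of these indices above a grid point is at most $D/Q$. The total number of conditions is at most
\[
\frac DQ\,M(H+1)^{d-1}<D\binom{L+d}{d},
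\]
and the right side is the number of unknowns.

We may choose the grid with small coordinates, and such that the minimal equations of the $\omega_i$ over $\Qb[x,\xi]$ remain non-zero at each grid point. The relevant Puiseux coefficients then have small height, by the quantitative Eisenstein theorem \cite{biluborichev}. Cramer's rule gives a small non-zero solution.

\smallskip\noindent\emph{Step 4: local estimates.}
Fix $U$ such that the line $x\mapsto(x,U)$ meets $X$. Consider the Puiseux sections of $Y$ along this line whose label lies in $\CL$. Let
\[
a_i=\sum_{j\geq0}a_{ij}(U)x^j
\]
be the $i$-th elementary symmetric function of the values of $F$ on them.

By Abhyankar's lemma, the pullback of $Y$ by $x^{1/2\ell}$ extends to an \'etale cover along $x=0$ over these $U$. The set of sections with a given label is stable under the Galois action on coefficients and on roots of $x$. Hence the $a_{ij}$ are regular functions of these $U$, defined over $\Qb$.

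Cauchy's inequality on the tube gives $a_{ij}=O(\|U\|^{2iL+3j})$. So $a_{ij}$ is a polynomial of degree at most $2iL+3j$. Lemma~\ref{lem:converge} and \eqref{eq:omega} give $|a_{ij}|\leq C_\iota r_p^{-j}$ on $\|U\|=1$ at finite places, while $|a_{ij}|\leq C_\iota$ there at archimedean places. Therefore the truncation $a_i^\flat=\sum_{j<iM}a_{ij}x^j$ is a small polynomial, and
\[
|a_i(P)-a_i^\flat(P)|\leq C_\iota|x(P)|^{iM}\qquad(\iota\in\CS).
\]

By Step 3, $a_i=O(|x|^{iM})$ on each finite sheet, so the same holds for $a_i^\flat$. Every divisor above $x=0$ on the normalization of $W$ corresponds to a finite sheet, by the choice of $\xi$. Thus $a_i^\flat/x^{iM}$ is integral over $\Qb[W]$. Its minimal equation over a small linear Noether normalization of $W$ is monic and small. It follows that $|a_i^\flat(P)|\leq C_\iota|x(P)|^{iM}$ on $\CS$.

At each $\iota\in\CS$, the number $F(\tilde P)$ is a root of the monic polynomial with coefficients $\pm a_i(P)$. We conclude that
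\[
|F(\tilde P)|\leq C_\iota|x(P)|^M\qquad(\iota\in\CS).
\]

\smallskip\noindent\emph{Step 5: the product formula.}
We have $F(\tilde P)\neq0$. Otherwise the zero set of $F$ on $\tilde W$ would project to a small variety through $P$ of dimension less than $d$. By \eqref{eq:omega}, the height of $F(\tilde P)$ is at most $2Lh(P)$ plus a small quantity. The product formula now gives
\[
cL\int_\CS\log|x(P)|^{-1}\leq2Lh(P)+h^{o(1)}\leq cL\eta h.\qedhere
\]
\end{proof}

\section{Relations among local monodromy operators}

\subsection{Notation}\label{sec:setup}
Let $Z$ be as in Proposition~\ref{prop:Z}, and suppose that Theorem~\ref{thm:height} fails. Then there is a sequence of points $s\in\Sigma\cap(V\setminus Z)(\Qb)$ with $h=h(s)\to\infty$ and $[\Q(s):\Q]$ small. Let $K_s\supset\Q(s)$ be a field of small degree over which $\End(J_s)$ is defined.

The hull $W_1\subset V$ of $s$ has positive dimension, because $h$ is not small. Proposition~\ref{prop:Z} gives a decomposition $\sA\oplus\sB$, and hence an abelian subvariety $B\subset J_s$ of codimension at most $2$. Since $s\in\Sigma$, we have $r(B)\geq3$.

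Let $\CO\subset\End^0(B)$ be the unital algebra generated by the skew elements. We extend its elements by zero on $\sA$. It contains a skew element $\varphi_0$ of rank at least $3$ on homology. Indeed, if two independent skew elements both have rank $2$, their images are distinct elliptic curves, and their sum has rank $4$.

\subsubsection{Choice of a cluster}
The image of $\Lambda\cap\sA$ modulo $2$ is spanned by at most four subsets. As $n>16$, there are two indices which none of them separates. Move the corresponding branch points to $0$ and $\infty$, and let $z_i$ be the other branch points. Then
\[
\int\log\frac{\max_i|z_i|}{\min_i|z_i|}\gg h.
\]
At each embedding, sort the $|z_i|$ and take the largest ratio of two consecutive terms. There are boundedly many outcomes. So we may choose $k$ and the ordering in \eqref{eq:family}, with the two distinguished points first and last, such that the embeddings with
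\begin{equation}\label{eq:near}
\|u(s)\|=\|w(s)\|=1,\qquad|x(s)|<1
\end{equation}
have mass $\gg h$.

\subsubsection{Choice of embeddings}
Call a set of embeddings \emph{concentrated} if its members have the same $p$ and agree on $K_s$.

If the embeddings in \eqref{eq:near} with $p\in\{2,\infty\}$ carry half of the mass, let $\CS$ be a concentrated subset of them of maximal mass, and put $\sigma=1$. Otherwise, fix a Frobenius lift $\Fr_p\in\Gal(\Qb_p/\Q_p)$ for each odd $p$. Sort the embeddings in \eqref{eq:near} with odd $p$ by the restriction of $\iota^{-1}\Fr_p\iota$ to $K_s$. Let $\CS$ be a class of maximal mass, and extend the common restriction to $\sigma\in\Gal(\Qb/\Q)$. In both cases, $\CS$ has mass $h^{1-o(1)}$.

Put $P=(s,\sigma s)\in X$. Then $h(P)=O(h)$, and $\|U(P)\|=1$ on $\CS$. Let $W$ be the hull of $P$, with monodromy group $\Gamma$. By minimality, $W$ dominates $W_1$ and $\sigma W_1$. Geometric $\ell$-adic monodromy is invariant under conjugation, so $\bM_{\sigma W_1}$ is also as in Lemma~\ref{lem:satake}, with large summand $\sB'=H_1(\sigma B,\Q)$ and projector $\pr'$.

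Let $S$ be the simple factor of the connected algebraic monodromy group of $W$ which maps onto $\Sp(\sB)$. It acts trivially on the complements of $\sB$ and $\sB'$. There are two cases.
\begin{itemize}
\item \emph{The independent case:} $S$ acts trivially on $\sB'$.
\item \emph{The linked case:} $S$ maps onto $\Sp(\sB')$. Then $\Hom_S(\sB',\sB)$ is a variation of Hodge structure of rank one and weight zero. It is spanned by a quasi-isogeny $\psi\colon\sigma B\to B$, which $\Gamma$ preserves up to sign. We have $\psi\psi^\dagger=m$ for some $m\in\Q_{>0}$. Put $\vartheta(f)=\psi\,\sigma(f)\,\psi^{-1}$. This is an automorphism of $\CO$ commuting with $\dagger$.
\end{itemize}

Suppose that we are in the linked case and $\CS$ is not concentrated. At most one prime $p$ makes $pm$ a square. If it carries half of the mass of $\CS$, replace $\CS$ by a concentrated subset of maximal mass. Otherwise, remove the embeddings with this $p$. The mass remains $h^{1-o(1)}$.

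\subsubsection{Good primes}
The projector $\pr$ has small height in the basis of Lemma~\ref{lem:generators}. To see this, note that it lies in the semisimple algebra spanned by $\Gamma$, since $1-2\pr\in\Sp(\sB)$. Choose a basis of this algebra consisting of words $\gamma$ of bounded length in the generators. The numbers $\tr(\pr\gamma)$ are integers of small height, and they determine $\pr$. The same argument applies to $\pr'$. Cramer's rule then lets us choose $\psi$ of small height.

Let $\CR$ be either $\End(J_s\times J_{\sigma s})$ or the ring of Lemma~\ref{lem:reduction}(2) at an embedding in $\CS$. Call $f\in\CR_\Q$ \emph{moderate} if the logarithms of its denominator and of $1+\tr(ff^\dagger)$ are small. Sums, products and adjoints of moderate elements are moderate. The elements $\pr$, $\pr'$, $\psi^{\pm1}$, $\rho$ and $\rho'$ are moderate. By \eqref{eq:mw}, we may take $\varphi_0$ and a set of skew generators of $\CO$ to be moderate.

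Consider a $\dagger$-stable algebra generated by moderate elements. It is semisimple, by positivity, and has a basis of words of bounded length. The discriminant of this basis for the trace form is non-zero and has small height. Hence, for all but a small number of $\ell$, the $\Z_{(\ell)}$-span of the basis is the ring of all elements preserving the $\ell$-adic Tate module. Its reduction is then semisimple and acts faithfully on the $\ell$-torsion. We say that the algebra has \emph{good reduction} at such $\ell$.

Call an odd prime $\ell$ \emph{good} if the following conditions hold, omitting those on $\psi$ and $\vartheta$ in the independent case.
\begin{enumerate}
\item The operators $\pr$, $\pr'$ and $\psi^{\pm1}$ are $\ell$-integral.
\item The algebra $\CO$ has good reduction $\CO_\ell$, and $\varphi_0$ has rank at least $3$ modulo $\ell$.
\item If $\vartheta\neq1$ on $\CO$, then $\vartheta\neq1$ on $\CO_\ell$.
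\item The conclusion of Lemma~\ref{lem:nondeg} holds modulo $\ell$ along every boundary arc of $W$.
\end{enumerate}
All but a small number of primes are good. For (4), this follows from Lemmas~\ref{lem:nondeg} and~\ref{lem:generators}.

For odd $k$, a label determines projectors $e,e'$. We put
\[
\ep=\pr e\pr,\qquad\ep'=\psi\,\pr'e'\pr'\,\psi^{-1},
\]
the second in the linked case only. We regard both as operators on $\sB$.

A good prime $\ell$ is \emph{good for $\iota\in\CS$} if it differs from the residue characteristic of $\iota$. In the linked case with $k$ odd and $\CS$ not concentrated, we ask for more. There $\ep$ and $\ep'$ are moderate elements of $\CR_\Q$. We require that $\Q[\ep]$ and $\CO[\ep]$ have good reduction, and that $\ep'\not\equiv\ep$ modulo $\ell$ unless $\ep'=\ep$. The number of primes which are not good for $\iota$ is small, uniformly in $\iota$.

\subsection{The relations}

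\begin{definition}
Let a $\dagger$-stable semisimple algebra $\CO$ and a symmetric operator $\ep$ act on a symplectic space over an algebraically closed field. Call a simple $\CO[\ep]$-submodule \emph{single} if it has multiplicity one and the symplectic form is non-degenerate on it.

We say that $(\CO,\ep)$ is \emph{paired} if $\ep$ and $\CO[\ep]$ are semisimple, and for each single submodule $\sU$ there is a single submodule $\sU'\neq\sU$ with
\[
\dim\sU'=\dim\sU,\quad\dim\End_\CO\sU'=\dim\End_\CO\sU,\quad\dim\End_\ep\sU'=\dim\End_\ep\sU.
\]
\end{definition}

Fix a good prime $\ell$ and a point $\tilde P\in Y$ above $P$. Using the bases $\tilde P$, we regard labels as acting on the $\ell$-torsion at $P$.

\begin{prop}\label{prop:relations}
Let $\iota\in\CS$ be such that $\ell$ is good for $\iota$ and $|x(P)|<r_p$. Then the label of $\tilde P$ at $\iota$ satisfies the following relation, which is independent of $\iota$.
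\begin{enumerate}
\item[(R1)] If $k$ is even: $\tr((\rho-1)\varphi)=0$, for a fixed non-zero skew $\varphi\in\CO_\ell$.
\item[(R2)] If $k$ is odd and $\CS$ is concentrated: $\tr((e\varphi_0)^2)=t$, for a fixed $t\in\F_\ell$.
\item[(R3)] Otherwise, in the independent case: $\tr((e\varphi_0)^2)=\tr((e'\sigma(\varphi_0))^2)$.
\item[(R4)] Otherwise, in the linked case: either $(\CO_\ell,\ep)$ is paired over $\overline\F_\ell$, or $(\ep',\vartheta)\neq(\ep,1)$ and there is an invertible operator $\pi$ with
\begin{equation}\label{eq:twist}
\pi\ep\pi^{-1}=\ep',\qquad\pi f\pi^{-1}=\vartheta(f)\quad(f\in\CO_\ell).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
If $\CS$ is concentrated, all its members give the same local Jacobian, with the same endomorphisms and the same local monodromy. This gives (R2). It also gives (R1), on taking $\varphi$ in the kernel of the linear form $\tr((\rho-1)\,\cdot)$. If $\CS$ is not concentrated, (R1) is Lemma~\ref{lem:reduction}(1).

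In the remaining cases, $\Fr_p$ maps $T_\ell J_{\iota s}$ to $T_\ell J_{\iota\sigma s}$. It carries $e$ to $e'$, and each endomorphism $f$ to $\sigma(f)$. This gives (R3). In the linked case, it gives \eqref{eq:twist} on $T_\ell B$, with $\pi=\psi\circ\Fr_p$.

It remains to treat the case $(\ep',\vartheta)\equiv(\ep,1)$ modulo $\ell$. Since $\ell$ is good for $\iota$, these congruences are equalities. So $\pi$ commutes with the semisimple $\Q$-algebra $\CO[\ep]$.

Let $\sU\subset V_\ell B\otimes\Qb_\ell$ be a single submodule. It belongs to a simple factor of $\CO[\ep]$, with central idempotent $c$, and to an embedding of the centre of that factor. The operator $\pi$ acts on $\sU$ by a scalar $\lambda$. Since $\pi$ multiplies the symplectic form by $pm$, we have $\lambda^2=pm$.

Suppose that the centre is $\Q$. Then $\sU$ is the whole image of $c$. On the Tate module of the reduction, $\Fr_p$ is induced by the relative Frobenius isogeny. Thus $\pi c$ acts on $V_\ell\CG_0$ through an element of $\End^0(\CG_0)$, and has rational trace there. This trace is $\lambda\dim(cV_\ell\CG_0)$, and the dimension is non-zero by Lemma~\ref{lem:reduction}(2). Hence $pm$ is a square, which we have excluded.

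So the centre has another embedding. The character of $\CO[\ep]$ is rational, so this embedding gives a Galois conjugate submodule $\sU'\neq\sU$, which is again single. Conjugation permutes the multiplicities of the simple $\CO$-modules and of the eigenvalues of $\ep$. Thus $(\CO,\ep)$ is paired over $\Qb_\ell$.

By good reduction, the integral forms of $\CO$, $\Q[\ep]$ and $\CO[\ep]$ become products of matrix algebras over the Witt vectors of $\overline\F_\ell$. So the decomposition into simple modules, their duality and all the multiplicities are unchanged modulo $\ell$. This proves (R4).
\end{proof}

\subsection{Non-triviality}

\begin{prop}\label{prop:nontrivial}
There are constants $\ell_0,d_0$, depending only on $g$, with the following property. Let $\sB$ be a symplectic space with $14\leq\dim\sB\leq2g$, over an algebraically closed field of characteristic $0$ or greater than $\ell_0$. Let $\CO\subset\End(\sB)$ be a semisimple unital algebra generated by its space $\CO^-$ of skew elements. Suppose that $\dim\CO^-\geq3$ and that $\varphi_0\in\CO^-$ has rank at least $3$.

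Let $\ep,\ep'$ be symmetric operators, with $\ep$ non-scalar, and let $\vartheta$ be an automorphism of $\CO$ commuting with $\dagger$. For $\gamma\in\Sp(\sB)$, write $\ep_\gamma=\gamma\ep\gamma^{-1}$.
\begin{enumerate}
\item The function $\gamma\mapsto\tr((\ep_\gamma\varphi_0)^2)$ is not constant.
\item If $(\ep',\vartheta)\neq(\ep,1)$, then the set of $\gamma$ for which some $\pi$ conjugates $\ep_\gamma$ to $\ep'_\gamma$ and induces $\vartheta$ on $\CO$ is not Zariski dense.
\item The set of $\gamma$ for which $(\CO,\ep_\gamma)$ is paired is not Zariski dense.
\end{enumerate}
The sets in (2) and (3) lie in the zero locus of a polynomial of degree at most $d_0$ which is non-zero on $\Sp(\sB)$.
\end{prop}

\begin{proof}
These sets vary in constructible families over $\Z$, and density in the fibre is a constructible condition. So the degree bound is automatic, and it suffices to prove (1)--(3) over $\CC$.

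\smallskip\noindent\emph{Isotropic planes.}
For skew $\varphi$, let $q_\varphi(a,b)=\langle a,\varphi b\rangle$, a symmetric form, and put $q_\varphi(a)=q_\varphi(a,a)$. Let $a,b$ be independent vectors with $\langle a,b\rangle=0$. The operator
\[
\nu(v)=\langle a,v\rangle b-\langle b,v\rangle a
\]
is symmetric. For any operator $f$, let $[f]$ be the restriction of $\nu f$ to the plane spanned by $a,b$. Then $\tr(\nu f_1\cdots\nu f_j)=\tr([f_1]\cdots[f_j])$. If $f$ is symmetric, $[f]$ is the scalar $\langle a,fb\rangle$. If $\varphi$ is skew, then
\[
[\varphi]=\begin{pmatrix}-q_\varphi(a,b)&-q_\varphi(b)\\q_\varphi(a)&q_\varphi(a,b)\end{pmatrix}.
\]

We claim that, for any $\varphi_1\in\CO^-$ of rank at least $3$, there is such a plane with
\begin{equation}\label{eq:plane}
\det[\varphi_1]\neq0,\qquad[\CO^-]=\mathfrak{sl}_2.
\end{equation}
Take independent forms $q_1,q_2,q_3$ from $\CO^-$, with $q_1=q_{\varphi_1}$. The quadric $q_1=0$ is irreducible. After subtracting a multiple of $q_3$ from $q_2$, the set $q_1=q_2=0$ has a component on which $q_3$ is not identically zero. Let $a$ be a general point of this component, which has codimension $2$.

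The eigenspaces of $\varphi_1$ have codimension at least $3$, so $a$ is not an eigenvector. Hence some $b\in a^\perp$ has $q_1(a,b)\neq0$. Adding a multiple of $a$, we arrange that $q_1(b)=0$. Since $a$ is general, $a^\perp$ contains no component of $q_1=q_2=0$. So we may move $b$ in $a^\perp\cap\{q_1=0\}$ to get $q_2(b)\neq0$. The three forms then restrict independently to the plane, which proves \eqref{eq:plane}.

Next, complete any such pair $a,b$ to a symplectic basis, with dual vectors $a^*,b^*$. Let $\mu(t)\in\Sp(\sB)$ act by $t$ on $a,b$, by $t^{-1}$ on $a^*,b^*$, and trivially on the other basis vectors. Then
\begin{equation}\label{eq:limit}
\lim_{t\to\infty}t^{-2}\ep_{\mu(t)\gamma}=c(\ep_\gamma)\,\nu,\qquad c(\ep):=\langle a^*,\ep b^*\rangle.
\end{equation}
If $c(\ep_\gamma)=0$ for all $\gamma$, then $\langle v,\ep v'\rangle=0$ whenever $\langle v,v'\rangle=0$, and so $\ep$ is scalar. Assertion (1) now follows from \eqref{eq:plane} and \eqref{eq:limit}.

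\smallskip\noindent\emph{Proof of (2).}
Suppose that the set is dense. Then
\[
\tr(\ep_\gamma f_1\cdots\ep_\gamma f_j)=\tr(\ep'_\gamma\vartheta(f_1)\cdots\ep'_\gamma\vartheta(f_j))
\]
for all $\gamma$ and all $f_i\in\CO$. Take $j=2$ and apply \eqref{eq:limit} with a plane as in \eqref{eq:plane}. We find that $c(\ep'_\gamma)=\kappa c(\ep_\gamma)$ for a constant $\kappa\neq0$. Thus $\ep'-\kappa\ep$ is scalar. Applying \eqref{eq:limit} again, we obtain, for every isotropic plane,
\begin{equation}\label{eq:words}
\tr([f_1]\cdots[f_j])=\kappa^j\tr([\vartheta f_1]\cdots[\vartheta f_j]).
\end{equation}

Let $\varphi\in\CO^-$ have rank at least $3$. Put $q=q_\varphi$ and $q'=\kappa q_{\vartheta\varphi}$; these forms have the same rank. For a general point $a$ of the quadric $q=0$, the case $j=2$ of \eqref{eq:words} gives
\[
q'(a)q'(b)=q'(a,b)^2-q(a,b)^2\qquad(b\in a^\perp).
\]
The right side has rank at most $2$ in $b$. But $q'$ has rank at least $3$ on $a^\perp$. This is clear if $q'$ has rank at least $5$. Otherwise $a$ lies outside the image of $\vartheta\varphi$, and the rank does not drop.

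Hence $q'(a)=0$, so $q'$ is a multiple of $q$. By \eqref{eq:plane}, $q'=\pm q$. It follows that $\kappa\vartheta=\pm1$ on $\CO^-$. The trace of a triple product is not identically zero on $\mathfrak{sl}_2$, so the case $j=3$ of \eqref{eq:words} shows that the sign is $+$.

Suppose that $\kappa\neq1$. Then $\vartheta$ multiplies a commutator of skew elements both by $\kappa^{-1}$ and by $\kappa^{-2}$, so $\CO$ is commutative. For $\varphi,\varphi'\in\CO^-$, the product $\varphi\varphi'$ is symmetric. The case $j=1$ of \eqref{eq:words} gives $[\varphi\varphi']=0$ for every plane, so $\varphi\varphi'$ is scalar. As $\CO$ has no nilpotents, a non-zero $\varphi$ is invertible, and every $\varphi'$ is a multiple of $\varphi^{-1}$. This contradicts $\dim\CO^-\geq3$.

Thus $\kappa=1$ and $\vartheta=1$. The operator $\ep'-\ep$ is a scalar of trace zero, so $\ep'=\ep$. This proves (2).

\smallskip\noindent\emph{Proof of (3).}
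The argument is modelled on the generic decomposition of quiver representations \cite{schofield}. By \eqref{eq:plane}, choose a plane and $\varphi,\varphi'\in\CO^-$ with $[\varphi]=\operatorname{diag}(1,-1)$ and $[\varphi']a=b$. Consider the following conditions on a symmetric operator $\beta$.
\begin{itemize}
\item The operator $\beta\varphi$ has simple eigenvalues $\pm\lambda\neq0$. Let $v$ be an eigenvector for $\lambda$.
\item The vector $\beta\varphi'v$ has a non-zero component in the $(-\lambda)$-eigenline.
\item We have $\beta\varphi v\neq\varphi\beta v$, and $v,\varphi v,\varphi'v$ are independent.
\end{itemize}
These conditions are invariant under scaling. They are open, since the spectrum of $\beta\varphi$ is symmetric about $0$. They hold for $\beta=\nu$ and $v=a$. By \eqref{eq:limit}, they hold for $\beta=\ep_\gamma$ with $\gamma$ general.

Suppose that $(\CO,\beta)$ is paired for such a $\beta$. Since $\lambda$ is a simple eigenvalue, $v$ generates a simple $\CO[\beta]$-module $\sU$ of multiplicity one. This module contains the $(-\lambda)$-eigenline. As $(\beta\varphi)^\dagger=-\varphi\beta$, the dual of $\sU$ also has $\lambda$ as an eigenvalue. So $\sU$ is self-dual, and hence single. Moreover, $\beta$ is not scalar on $\sU$, and the image of $\CO$ in $\End(\sU)$ has dimension at least $3$.

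Put $d=\dim\sU$. Let $m_i$ be the multiplicities of the eigenvalues of $\beta$ on $\sU$, with maximum $m_0$. Let the simple $\CO$-modules occurring in $\sU$ have dimensions $d_j$ and multiplicities $n_j$. No eigenspace of $\beta$ contains a non-zero $\CO$-submodule of $\sU$, so $n_j\leq d_j(d-m_0)$. Therefore
\[
\dim\End_\beta\sU+\dim\End_\CO\sU=\sum m_i^2+\sum n_j^2\leq dm_0+d(d-m_0)=d^2.
\]
Equality would force $m_0\leq d/2$ and $d=(d-m_0)\sum d_j^2$, whence $\sum d_j^2\leq2$. But $\sum d_j^2$ is the dimension of the image of $\CO$. So the inequality is strict.

Let $\sU'$ be the second single submodule given by the definition. It is orthogonal to $\sU$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:ext}
\Hom_\beta(\sU,\sU')+\Hom_\CO(\sU,\sU')\neq\Hom(\sU,\sU').
\end{equation}

If the set in (3) were dense, we could choose the orthogonal projectors $E,E'$ onto such $\sU,\sU'$ holomorphically in $\gamma$, on some open set. Differentiate the identities $[E,\CO]=0$ and $[E,\beta]=0$ in a direction $T\in\mathfrak{sp}(\sB)$. This gives
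\[
E'\dot EE\in\Hom_\CO(\sU,\sU'),\qquad E'TE-E'\dot EE\in\Hom_\beta(\sU,\sU').
\]
Every linear map $\sU\to\sU'$ has the form $E'TE$. This contradicts \eqref{eq:ext}.
\end{proof}

\section{Height bounds and applications}

\subsection{The height bound}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Suppose that the theorem fails, and use the notation of Section~\ref{sec:setup}. Write the mass of $\CS$ as $4\eta h$, so that $1/\eta$ is small. Let $Q$ be given by Proposition~\ref{prop:runge}. Take $\ell_0$ and $d_0\geq4$ as in Proposition~\ref{prop:nontrivial}.

All but a small number of primes $\ell\leq h$ are good, exceed $\ell_0$ and satisfy Lemma~\ref{lem:density}. Each $\iota\in\CS$ excludes a uniformly small number of further primes. By averaging, we find such a prime $\ell$ which is small and is good for a subset of $\CS$ of mass at least $2\eta h$.

Let $\CL$ be the set of labels satisfying the relation of Proposition~\ref{prop:relations}. The embeddings in $\CS$ with $|x(P)|\geq r_p$ have small mass. Hence the embeddings in $\CS$ at which $|x(P)|<r_p$ and the label of $\tilde P$ lies in $\CL$ have mass greater than $\eta h$.

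Now take a point on a boundary arc of $W$. The points of $\tilde W$ above it are indexed by $\gamma\in\Gamma_\ell$, and their labels are the conjugates of one label by $\gamma$. We claim that the $\gamma$ giving labels in $\CL$ are zeros of a polynomial of degree at most $d_0$ which vanishes on no coset $\gamma S(\overline\F_\ell)$.

For (R1), the polynomial is $\langle\gamma\pr\delta,\varphi\gamma\pr\delta\rangle$. Here $\pr\delta\neq0$ modulo $\ell$, and $S$ is transitive on the non-zero vectors of $\sB$. For the other relations, $\ep$ is non-scalar modulo $\ell$. Proposition~\ref{prop:nontrivial}(1) then treats (R2). It also treats (R3), since there $S$ acts trivially on the second factor. In (R4), the group $\Gamma$ conjugates $\ep$ and $\ep'$ by the same element of $\Sp(\sB)$, and parts (2) and (3) apply.

By Lemma~\ref{lem:density}, the proportion of labels in $\CL$ is at most $1/Q$. This contradicts Proposition~\ref{prop:runge}.
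\end{proof}

\subsection{Point counting}\label{sec:counting}
Let $\mathfrak H_g$ be Siegel space, of dimension $N_g=g(g+1)/2$, viewed inside the Lagrangian Grassmannian. For a tuple $\mathbf f$ of matrices of size $2g$, let $A_{\mathbf f}$ be the algebraic set of Lagrangians stable under $\mathbf f$.

Let $J\in\Sigma$ have period point $\tau$, and let $\mathbf f$ span $\End^0(J)$. Near $\tau$, the set $A_{\mathbf f}$ uniformizes the special subvariety attached to the centralizer of $\End^0(J)$. If its codimension were at most $2g-1$, Lemma~\ref{lem:satake} would give $B\subset J$ of codimension at most $2$ with $\End^0(B)=\Q$. Hence
\begin{equation}\label{eq:codim}
\dim_\tau A_{\mathbf f}\leq N_g-2g.
\end{equation}

\begin{prop}\label{prop:finite}
Let $V$ and $Z$ be as in Proposition~\ref{prop:Z}. Then $\Sigma\cap(V\setminus Z)(\CC)$ is a finite set of algebraic points.
\end{prop}

\begin{proof}
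A non-algebraic point $s\in V\setminus Z$ is a generic point of a $\Qb$-subvariety of positive dimension. By Proposition~\ref{prop:Z}, $J_s$ has an abelian subvariety $B$ of codimension at most $2$ with $\End^0(B)=\Q$. So $s\notin\Sigma$.

Suppose that the set is infinite. By Theorem~\ref{thm:height} and Northcott's theorem, it contains points $s$ of arbitrarily large degree $D$. Their conjugates over a field of definition of $V$ and $Z$ give $\gg D$ points of $\Ag$.

Take their period points $\tau$ in the Siegel fundamental domain. The matrix lemma \cite{autissier} gives $\|\operatorname{Im}\tau\|\ll Dh(s)$. The Gram matrix of the Hodge metric and its inverse have entries $O(\|\operatorname{Im}\tau\|)$. By \eqref{eq:mw} and Theorem~\ref{thm:height}, each endomorphism algebra is thus spanned by a tuple $\mathbf f$ of $4g^2$ integer matrices with entries $\ll D^{O(1)}$.

Consider the pairs $(\mathbf f,\tau)$ such that $\mathbf f$ is real, $\tau$ lies in the fundamental domain above the image of $V\setminus Z$, $\tau\in A_{\mathbf f}$, and \eqref{eq:codim} holds. This set is definable in $\R_{\mathrm{an},\exp}$ \cite{ps}.

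We apply the counting theorem of Habegger and Pila \cite[Corollary~7.2]{hp}. For each $\epsilon>0$ it gives a constant $c_\epsilon$ with the following property. If more than $c_\epsilon T^\epsilon$ values of $\tau$ occur with $\mathbf f$ integral and of size at most $T$, then the set contains a real analytic arc $(\mathbf f(t),\tau(t))$ with $\mathbf f(t)$ semialgebraic and $\tau(t)$ non-constant. For large $D$, we obtain such an arc.

The tuples $\mathbf f(t)$ lie on a complex algebraic curve. By \eqref{eq:codim}, the Zariski closure $A$ of the arc $\tau(t)$ has dimension at most $N_g-2g+1$. Let $W\subset V$ be the Zariski closure of a lift of the image of the arc. Then $\dim W>0$ and $W\not\subset Z$.

The graph of the uniformization meets the product of $A$ and the image of $W$ in a complex analytic set of positive dimension containing the arc. The Ax--Schanuel theorem \cite{mpt}, in the form of \cite[Theorem~1.1]{gao}, therefore gives $\dim A+\dim W\geq\dim\langle W\rangle+1$. Hence
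\[
\operatorname{def}(W)\leq N_g-2g<N_g-\dim V=\operatorname{def}(V).
\]
Proposition~\ref{prop:Z} now gives $W\subset Z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V$ be an irreducible component of the smallest closed $\Qb$-subvariety of $\CM$ containing $\Sigma$. If $V$ is a point, it lies in $\Sigma$ and is not Hodge generic. If $\dim V>0$, Proposition~\ref{prop:finite} shows that it is not Hodge generic. So each of the finitely many components maps into a proper special subvariety.
\end{proof}

\subsection{Endomorphism algebras and quadratic twists}

\begin{proof}[Proof of Corollary~\ref{cor:applications}]
By Theorem~\ref{thm:main}, for $f$ in a dense open set the Jacobian $J$ has an abelian subvariety $B$ of codimension at most $2$ with $r(B)\leq2$.

If $J$ is simple, then $B=J$. Let $e_0$ be the degree of the maximal totally real subfield of the centre of $\End^0(J)$, and let $d^2$ be the dimension of $\End^0(J)$ over its centre. For Albert types I, II, III and IV, the number $r(J)$ equals $0$, $e_0$, $3e_0$ and $e_0d^2$ respectively. This gives (1).

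The rank of the twist of $E$ by $f$ equals the rank of $\Hom(J,E)$. If $E$ occurs in $J$ with multiplicity $j$ up to isogeny, it occurs in $B$ with multiplicity at least $j-2$. Now $r(E^3)=3$ if $E$ has no CM, and $r(E^2)=4$ if $E$ has CM. So $j\leq4$ in the first case and $j\leq3$ in the second. The rank is $j$ in the first case and $2j$ in the second, which gives (2).
\end{proof}

\end{document}
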